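\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\x{\times}
\def\d{\partial}
\def\phi{\varphi}
\def\eps{\varepsilon}
\def\incl{\hookrightarrow}
\def\id{\mathrm{id}}
\def\pr{\mathrm{pr}}
\def\vol{\mathrm{vol}}
\def\Int{\mathrm{int}\,}
\def\Diff{\mathrm{Diff}}

\title[Inequivalent knots with the same complement]{Inequivalent knots with the same complement in every dimension greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

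\begin{document}

\begin{abstract}
For every $n\geq 3$ we construct infinitely many pairs of smooth $n$-knots in $S^{n+2}$ which have diffeomorphic complements but are not topologically equivalent. With the theorems of Gordon for $n=2$ and of Gordon and Luecke for $n=1$, this settles the knot complement problem in all dimensions. Our knots are fibered and slice, and their Alexander modules vanish. We also show that every $n$-knot with $n\geq 3$ is a connected summand of, and concordant to, a knot that is not determined by its complement. The examples come from a loop of rotations of a classical knot, spliced along a framed link that represents a Whitehead product or its composite with a Hopf map. They are distinguished by maps to an aspherical complex.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
A knot determines its complement, and our subject is the converse. An \emph{$n$-knot} is a smoothly embedded $S^n$ in $S^{n+2}$. Two knots are \emph{equivalent} if some homeomorphism of $S^{n+2}$ carries one onto the other, with no condition on orientations. Classical knots are determined by their complements \cite{GL}. For $n\geq 2$, a given exterior belongs to at most two knots \cite{Gluck, Browder, LS}, namely a knot $K$ and the \emph{twin} $K^*$ obtained by regluing its tubular neighborhood with a twist. A knot equivalent to its twin is called \emph{reflexive}. These results of the 1960s left the following problem:
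\begin{quote}
For which $n$ are there two inequivalent $n$-knots with the same complement?
\end{quote}
We show that the answer is every $n\geq 2$. Our construction has some features in common with an approach that Havens and Koytcheff \cite{HK}, following Hatcher and Budney, used to study spaces of classical links.

\subsection{Context: previous results of Cappell--Shaneson, Gordon, and Suciu}
Non-reflexive $n$-knots were known in the following dimensions.
\begin{itemize}
\item Cappell and Shaneson \cite{CS} found examples for $n=3,4,5$. Their knots are fibered by punctured tori. Each dimension requires an integer matrix satisfying a system of Diophantine conditions, and such matrices have been found for only a few further small values of $n$, notably $n=6,7$ by Gu and Jiang; see \cite{EIP}.
\item Gordon \cite{Gordon4} found examples for $n=2$ among twist-spun knots whose closed fibers are aspherical.
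\item Suciu \cite{Suciu} found examples for all $n\equiv 3,4 \pmod 8$. He applied Roseman's frame-spinning \cite{Roseman} to 2-knots, and reduced the problem to the nonvanishing of a composite with the Hopf map in the homotopy groups of $S^3$.
\end{itemize}
To our knowledge, the problem was open for all but finitely many $n$ in each of the other six residue classes modulo 8.

\subsection{Main results}
A knot is \emph{fibered} if its exterior is a bundle over $S^1$, compatibly with the projection of the boundary $S^n\x S^1$. It is \emph{slice} if it is smoothly concordant to the unknot. Its \emph{Alexander modules} are the reduced homology groups of the infinite cyclic cover of its exterior.

\subsubsection*{\textbf{Pairs of knots with the same complement}}

\begin{theorem}
\label{T:Main}
For every $n\geq 3$ there are infinitely many pairs $(K,K^*)$ of smooth $n$-knots in the standard sphere $S^{n+2}$ such that
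\begin{itemize}
\item[(i)] the exteriors of $K$ and $K^*$ are diffeomorphic;
\item[(ii)] no homeomorphism of $S^{n+2}$ carries $K$ onto $K^*$;
\item[(iii)] $K$ and $K^*$ are slice, and they are fibered with acyclic fiber.
\end{itemize}
Different pairs have non-isomorphic knot groups.
\end{theorem}

Combining this with \cite{GL} and \cite{Gordon4} gives the full answer.

\begin{corollary}
All $n$-knots are determined by their complements if and only if $n=1$. \qed
\end{corollary}

\subsubsection*{\textbf{Connected sums and concordance}}
The construction can be started from any knot.

\begin{theorem}
\label{T:Sums}
Let $L$ be an $n$-knot with $n\geq 3$. There is a slice $n$-knot $K_0$, fibered with acyclic fiber, such that $L\# K_0$ is not reflexive. In particular, $L$ is concordant to a non-reflexive knot with the same Alexander modules as $L$.
\end{theorem}

The twin of $L\#K_0$ lies in a smooth homotopy sphere, so it is a locally flat knot in the topological sphere $S^{n+2}$. That homotopy sphere is diffeomorphic to the one containing the twin of $L$.

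\subsubsection*{\textbf{Remarks on the method}}
Havens and Koytcheff study a space of embeddings through the diffeomorphisms of the complement. A loop of rotations of a framed knot then becomes a Dehn twist along a torus. They use the asphericity of the complement and the center of its fundamental group to show that such twists are nontrivial \cite[Section 3.2]{HK}, and they pass to more complicated links by splicing \cite[Section 6]{HK}. The regluing that produces $K^*$ is also given by a loop of rotations, and we treat it in three steps.

First, a loop of rotations of a hyperbolic knot gives a Dehn twist on a punctured homology 3-sphere. Its mapping torus $X$ is a homology $D^3\x S^1$. Second, we splice copies of $X$ into the exterior of an $n$-knot along a framed link of codimension three in $D^{n+1}$, which represents a class $\alpha\in\pi_{n+1}(S^3\vee S^3)$. Third, we map the new exterior to an aspherical complex whose fundamental group has cyclic centralizers. Each such map gives a class in $\pi_{n+2}(S^3\vee S^3)$. For $K$ all of these classes vanish, while for $K^*$ one of them is $\pm\,\alpha\circ\eta$, where $\eta$ is the Hopf map. Hilton's theorem provides $\alpha$ with $\alpha\circ\eta\neq 0$ in every dimension.

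Several ingredients come from earlier work. The manifold $X$ is the exterior of a 2-knot in a homotopy sphere, of a kind studied by Plotnick \cite{Plotnick}. Splicing in $X$ generalizes frame-spinning, and the role of $\alpha\circ\eta$ was found by Suciu \cite{Suciu}, whose paper is the closest to this one. Frame-spinning produces only classes $\alpha$ that are suspensions. Our use of arbitrary framed links, and of a wedge of two spheres, makes Whitehead products available. Forming a homotopy class by collapsing part of an aspherical space is an idea from Orr's link invariants \cite{Orr}. The volume estimate used for Theorem \ref{T:Sums} is a variant of Thurston's straightening of simplices \cite{Thurston}.

The method needs a large knot group, and it says nothing about knots with group $\Z$.

\subsection{Organization of the paper}
Section \ref{S:Prelims} fixes notation, lists the results that we quote, and produces the classes $\alpha$ and the homology 3-spheres that we need. Section \ref{S:Target} introduces the aspherical complex and the resulting knot invariant. Section \ref{S:Rotations} studies the manifold $X$, and Section \ref{S:Splicing} constructs the knots. In Section \ref{S:Twins} we compute the invariant and prove Theorems \ref{T:Main} and \ref{T:Sums}. Section \ref{S:Examples} gives examples.

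\section{Preliminaries}
\label{S:Prelims}
Sections \ref{S:Notation} and \ref{S:Background} contain conventions and known theorems. Sections \ref{S:Wedge} and \ref{S:HomologySpheres} draw from them the two inputs to the construction.

\subsection{Notation and basic definitions}
\label{S:Notation}
Throughout, $n\geq 3$.

\smallskip\noindent Knots:
\begin{itemize}
\item From now on we allow a knot $K\cong S^n$ to lie in any smooth homotopy $(n+2)$-sphere, which we call $S_K$. It has a tubular neighborhood $S^n\x D^2$. Its \emph{exterior} is $C_K:=S_K-S^n\x \Int D^2$.
\item We regard $S^1$ as the unit circle in $\C$. For $s\in S^1$, let $\rho_s\in SO_m$ be rotation by $s$ in the first two coordinates. The loop $s\mapsto\rho_s$ generates $\pi_1(SO_m)\cong\Z/2$ for $m\geq 3$.
\item The \emph{twin} $K^*$ is $S^n\x 0$ in $S_{K^*}:=C_K\cup_\tau (S^n\x D^2)$, where $\tau(x,s)=(\rho_s x,s)$. The manifold $S_{K^*}$ is again a homotopy sphere, and $C_{K^*}=C_K$.
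\item $K$ is \emph{reflexive} if the pairs $(S_K,K)$ and $(S_{K^*},K^*)$ are homeomorphic.
\item The exterior of the unknot is $D^{n+1}\x S^1$, over which $\tau$ extends. So the twin of the unknot is the unknot in the standard sphere.
\end{itemize}
Homotopy groups:
\begin{itemize}
\item $Y:=S^3\vee S^3$, and $a,b\in\pi_3(Y)$ are the inclusions of the two summands.
\item $\eta$ denotes the generator of $\pi_{m+1}(S^m)\cong\Z/2$, for any $m\geq 3$.
\end{itemize}

\subsection{Background on homotopy groups and hyperbolic manifolds}
\label{S:Background}
We use the following results.
\begin{itemize}
\item (Hilton \cite{Hilton}): Put $w_1:=b$ and $w_{j+1}:=[a,w_j]$, so that $w_j\in\pi_{2j+1}(Y)$. These are basic Whitehead products, and composition with $w_j$ is an injection $\pi_i(S^{2j+1})\to\pi_i(Y)$ for all $i$.
\item (Pontryagin \cite{Pontryagin}): Let $m\geq 3$. Then $\eta\circ\eta\neq 0$ in $\pi_{m+2}(S^m)$. A round circle in $\R^{m+1}$, framed by its outward normal and $m-1$ constant vectors, represents $0\in\pi_{m+1}(S^m)$. After twisting the framing by $\rho_s$, it represents $\eta$. Equivalently, the $J$-homomorphism $\pi_1(SO_m)\to\pi_{m+1}(S^m)$ is an isomorphism.
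\item (Smale \cite{Smale}): A simply connected smooth $h$-cobordism of dimension at least 6 is a product. A smooth homotopy sphere of dimension at least 5 is homeomorphic to a sphere.
\item (Thurston \cite{Thurston}): Let $J\subset S^3$ be a hyperbolic knot. For large $k$, the result of $1/k$ surgery on $J$ has a hyperbolic metric in which the core of the filling solid torus is a geodesic. As $k\to\infty$, its volume tends to that of $S^3-J$.
\item (Casson--Gordon \cite{CG}): If $m\geq 3$ is odd and $\gcd(m,l)=1$, the 2-bridge knot with fraction $m^2/(ml+1)$ is ribbon, hence slice.
\item (Menasco \cite{Menasco}, Lackenby \cite{Lackenby}): A 2-bridge knot that is not a torus knot is hyperbolic. If a hyperbolic knot has a prime alternating diagram with $t$ twist regions, its volume is at least $v_3(t-2)/2$. Here $v_3$ is the maximal volume of a geodesic tetrahedron in $\mathbb{H}^3$, with ideal vertices allowed.
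\end{itemize}

\subsection{Maps to a wedge of two 3-spheres}
\label{S:Wedge}

\begin{lemma}
\label{L:Alpha}
For each $n\geq 3$ there is a class $\alpha\in\pi_{n+1}(Y)$ with $\alpha\circ\eta\neq 0$.
\end{lemma}
\begin{proof}
If $n=2j$, take $\alpha=w_j$. If $n=2j+1$, take $\alpha=w_j\circ\eta$. Then $\alpha\circ\eta$ is the image of $\eta$ or of $\eta\circ\eta$ under Hilton's injection.
\end{proof}

\begin{lemma}
\label{L:Circle}
Let $A$ be a CW complex containing $S^1$ as a subcomplex. Two based maps $A/S^1\to Y$ are based homotopic if their composites with $A\to A/S^1$ are homotopic.
\end{lemma}
\begin{proof}
A homotopy $A\x I\to Y$ between the composites restricts to a map $S^1\x I\to Y$ that is constant on both ends. Since $Y$ is 2-connected, this restriction is homotopic to the constant map relative to the ends. Apply homotopy extension.
\end{proof}

\subsection{Homology 3-spheres from slice knots}
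\label{S:HomologySpheres}

\begin{lemma}
\label{L:H}
There are closed hyperbolic 3-manifolds $H$ of arbitrarily large volume with these properties:
\begin{itemize}
\item[(a)] $H$ is a homology sphere obtained by surgery on a knot $J\subset S^3$, and the core $\gamma$ of the filling solid torus is a simple closed geodesic;
\item[(b)] $\pi_1(H)$ is normally generated by $\gamma$;
\item[(c)] $H$ bounds a compact contractible smooth 4-manifold $W$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $l<m$ be consecutive Fibonacci numbers with $m$ odd. The fractions $m^2/(ml+1)$ converge to an irrational number, so the lengths of their continued fractions tend to infinity. Hence so do the twist numbers of the standard alternating diagrams of the corresponding 2-bridge knots. This gives hyperbolic slice knots $J$ of arbitrarily large volume. Let $H$ be $1/k$ surgery on such a knot, with $k$ large. Then (a) holds, and $\vol(H)$ can be made as large as we wish.

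A meridian of $J$ normally generates $\pi_1(H)$. It lies on the boundary of the filling solid torus, so it is homotopic to a power of $\gamma$. This proves (b).

Part (c) is due to Gordon \cite{GordonContr}, and we recall the argument. Perform $1/k$ surgery along a concordance from $J$ to the unknot. The result is a homology cobordism from $H$ to $S^3$. Its fundamental group is normally generated by a meridian, which can be moved into the end $S^3$ and is therefore trivial. Capping off that end with a ball gives $W$.
\end{proof}

We fix such a manifold $H$ and write $G:=\pi_1(H)$. This group is perfect. Since $H$ is closed, orientable and hyperbolic, the centralizer of a nontrivial element of $G$ is cyclic. Since $\gamma$ is a simple closed geodesic, $\langle\gamma\rangle$ is maximal cyclic and thus malnormal: $\langle\gamma\rangle\cap g\langle\gamma\rangle g^{-1}=\{1\}$ for $g\notin\langle\gamma\rangle$.

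\section{An aspherical complex and an invariant of knots}
\label{S:Target}
In Section \ref{S:T} we define a complex $T$ and a map $c:T\to Y$. In Section \ref{S:Essential} we use them to divide knots into two classes. Section \ref{S:Volume} is needed only for Theorem \ref{T:Sums}.

\subsection{Two homology spheres glued along a geodesic}
\label{S:T}
Triangulate $H$ with $\gamma$ as a subcomplex. Let $c_H:H\to S^3$ collapse the complement of one open 3-simplex to the basepoint. Take two copies $H_a$ and $H_b$ of $H$, and set
\[
T:=H_a\cup_\gamma H_b, \qquad \Gamma:=\pi_1(T)=G*_{\langle\gamma\rangle}G.
\]
The pieces are aspherical and $\gamma$ is $\pi_1$-injective in each, so $T$ is aspherical. The two copies of $c_H$ give a map
\[
c:T\to Y,
\]
which is constant on the 2-skeleton $T^{(2)}$.

\begin{lemma}
\label{L:Centralizers}
The centralizer of a nontrivial element $z\in\Gamma$ is cyclic.
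\end{lemma}
\begin{proof}
The group $\Gamma$ acts without inversions on its Bass--Serre tree. By malnormality, no nontrivial element fixes two adjacent edges. If $z$ has a fixed point, its fixed set is thus a vertex or a single edge. The centralizer preserves this set, so it lies in a conjugate of a copy of $G$ containing $z$, and it is cyclic. Otherwise $z$ translates along an axis. The centralizer acts on this axis by translations, and it acts faithfully, so it embeds in $\Z$.
\end{proof}

\subsection{Essential and inessential knots}
\label{S:Essential}

\begin{definition}
Let $K$ be a knot. A continuous map $f:S_K-K\to T$ is \emph{admissible} if $f(U-K)\subset T^{(1)}$ for some neighborhood $U$ of $K$. Then $c\circ f$ is constant near $K$, so it extends to a map
\[
\widehat f:S_K\to Y.
\]
We call $K$ \emph{inessential} if $\widehat f$ is nullhomotopic for every admissible $f$, and \emph{essential} otherwise.
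\end{definition}

The definition involves only the topological pair $(S_K,K)$, and no orientations. So an essential knot is never equivalent to an inessential one.

A map $(C_K,\d C_K)\to (T,T^{(1)})$ becomes admissible when extended constantly along the radii of the tubular neighborhood. We use the same letter for the map and its extension.

\begin{proposition}
\label{P:Homotopy}
If two admissible maps $f_0,f_1:S_K-K\to T$ are homotopic, then so are $\widehat f_0$ and $\widehat f_1$.
\end{proposition}
\begin{proof}
Shrink the tubular neighborhood until both maps send its complement of $K$ into $T^{(1)}$, and let $C$ be the resulting exterior. Since $c$ is constant on $T^{(2)}$, it suffices to show that $f_0$ and $f_1$ are homotopic as maps of pairs $(C,\d C)\to(T,T^{(2)})$.

The graph $T^{(1)}$ is aspherical and $S^n$ is simply connected. So after homotopies of pairs $(C,\d C)\to(T,T^{(1)})$, we may assume that each $f_i$ depends only on the $S^1$ coordinate on $\d C=S^n\x S^1$. Let $h:C\x I\to T$ be a homotopy from $f_0$ to $f_1$, and pick $x_0\in S^n$. On $S^n\x S^1\x I$, compare $h$ with $h'(x,s,t):=h(x_0,s,t)$. They agree on
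\[
(S^n\x S^1\x\d I)\cup(\{x_0\}\x S^1\x I).
\]
The remaining cells have dimensions $n+1$ and $n+2$, and $T$ is aspherical. Hence $h|_{\d C\x I}$ is homotopic to $h'$ relative to $\d C\x\d I$. The map $h'$ factors through the annulus $S^1\x I$, so it can be deformed into $T^{(2)}$ relative to $\d C\x \d I$. Extending these deformations over $C\x I$ relative to $C\x\d I$ gives the required homotopy of pairs.
\end{proof}

\subsection{Homology spheres of large volume}
\label{S:Volume}

\begin{proposition}
\label{P:Volume}
For every finite connected simplicial complex $A$ there is a number $v(A)$ with the following property. If $\vol(H)>v(A)$, then $c\circ g$ is nullhomotopic for every map $g:A\to T$.
\end{proposition}
\begin{proof}
The universal cover $\widetilde T$ is a union of copies of $\mathbb{H}^3$, which we call \emph{chambers}, glued along lifts of $\gamma$, which we call \emph{seams}. Chambers and seams are the vertices and edges of the Bass--Serre tree. The seams in a chamber are geodesic lines at positive distance from one another.

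Let $F\subset\widetilde T$ be a nonempty finite set of points, none on a seam. Let $\mathcal T(F)$ be the subtree spanned by the chambers that meet $F$. The \emph{objects} of a chamber $O$ of $\mathcal T(F)$ are the points of $F$ in $O$ and the seams of $O$ that are edges of $\mathcal T(F)$. Define $\Lambda_O(F)\subset O$ to be
\begin{itemize}
\item the object itself, if there is only one;
\item the union of the objects and the shortest segment between them, if there are two;
\item the closed convex hull of the objects, if there are three or more.
\end{itemize}
Let $\Lambda(F)$ be the union of the sets $\Lambda_O(F)$. Each of these sets is contractible. Those in adjacent chambers meet exactly in a seam, and those in non-adjacent chambers are disjoint. So $\Lambda(F)$ is contractible. The assignment $F\mapsto\Lambda(F)$ is $\Gamma$-equivariant and preserves inclusions.

Suppose $|F|\leq k$. Attach to $\mathcal T(F)$ one leaf for each point of $F$, so that the valence of a chamber is its number of objects. Counting leaves shows that at most $k$ chambers have three or more objects, and each has at most $k$. The hull in such a chamber is spanned by at most $2k$ finite or ideal points, so it is covered by at most $(2k)^4$ geodesic tetrahedra. The other sets $\Lambda_O(F)$ have volume zero. Hence
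\[
\vol(\Lambda(F))\leq 16k^5v_3.
\]

Now let $k:=\dim A+1$, and let $v(A)$ be $16k^5v_3$ times the number of simplices of $A$. Deform $g$ so that no vertex maps to $\gamma$, and lift it to $\widetilde g:\widetilde A\to\widetilde T$. For a simplex $\sigma$ of $\widetilde A$, let $F_\sigma$ be the image of its vertex set. By induction on skeleta there is a $\pi_1(A)$-equivariant map $\widetilde A\to\widetilde T$ sending each $\sigma$ into $\Lambda(F_\sigma)$. It descends to a map $g':A\to T$, which is homotopic to $g$ since $T$ is aspherical. The image of $g'$ has volume at most $v(A)$.

If $\vol(H)>v(A)$, then $g'$ misses a point of $H_a-\gamma$ and a point of $H_b-\gamma$. An isotopy fixing $\gamma$ moves these points into the two open simplices used to define $c$. After this isotopy, $c\circ g'$ misses a point of each summand of $Y$, so it is nullhomotopic.
\end{proof}

\section{Loops of rotations and their mapping tori}
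\label{S:Rotations}
Here we build the 4-manifold $X$ that will replace $D^3\x S^1$. There are two ways to parametrize its boundary, and Lemma \ref{L:Parity} selects one. Proposition \ref{P:Block} then describes all maps to $Y$ that arise from $T$.

Write the filling solid torus of $H$ as $S^1\x D^2$, with $\gamma(s)=(s,0)$. For $\eps\in\{0,1\}$, consider the loop of rotations
\[
R^\eps_s(w,z):=(sw,s^\eps z), \qquad s\in S^1.
\]
Let $D^3\subset S^1\x D^2$ be a small round ball centered at $\gamma(1)$. Put $M:=H\x S^1$, and define
\[
e_\eps:D^3\x S^1\incl M,\qquad e_\eps(v,s):=(R^\eps_s(v),s).
\]
In suitable coordinates on $D^3$ we have $e_1(v,s)=e_0(\rho_sv,s)$. So the two embeddings have the same image $\Delta$, a tubular neighborhood of the circle $\mu:=\{(\gamma(s),s):s\in S^1\}$. Set
\[
X:=M-\Int\Delta.
\]
Projection to $S^1$ makes $X$ a bundle whose fiber is the acyclic manifold $H_0:=H-\Int D^3$.

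\begin{remark}
Extend $R^\eps_s$ to an isotopy of $H$ by damping it in a collar of the boundary of the exterior $C_J$ of $J$. The isotopy ends at a Dehn twist along the torus $\d C_J$. This twist is the element of $\pi_0\Diff(C_J;\d C_J)$ that corresponds in \cite[Section 3.2]{HK} to a loop of rotations of the framed knot $J$. The manifold $X$ is its mapping torus on $H_0$.
\end{remark}

Let $\kappa:X\to M$ be the map that stretches a collar of $\d X$ radially over $\Delta$. It restricts on $\d X$ to the projection onto $\mu$, and we use it to identify $X/\d X$ with $M/\mu$.

Since $D^3$ is contractible, the identity $\d X\to\d\Delta$ extends to a map
\[
\phi:X\to\Delta
\]
that commutes with the projections to $S^1$.

\begin{lemma}
\label{L:X}
\
\begin{itemize}
\item[(a)] The map $\kappa$ induces an isomorphism $\pi_1(X)\cong G\x\Z$, and this group is normally generated by $\mu$.
\item[(b)] The map $\phi$ induces a homotopy equivalence $\overline\phi:X/\d X\to\Delta/\d\Delta$.
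\end{itemize}
\end{lemma}
\begin{proof}
The first claim in (a) holds because $\mu$ has codimension three. The class of $\mu$ is $(\gamma,1)\in G\x\Z$, and killing it leaves the largest quotient of $G$ in which $\gamma$ is central. By Lemma \ref{L:H}(b), that quotient is generated by $\gamma$. It is also perfect, so it is trivial.

The fibers of $X$ and $\Delta$ over $S^1$ are acyclic, so $\phi$ is a homology equivalence. It is the identity on the boundary, so $\overline\phi$ is also a homology equivalence. Both quotients are simply connected, the first by (a). This proves (b).
\end{proof}

The composite $M\to H\xrightarrow{c_H}S^3$ is constant on $\mu$. So it induces a map
\[
r:X/\d X=M/\mu\to S^3,
\]
which is an isomorphism on $H_3$. Let $\pr_\eps:\Delta/\d\Delta\to D^3/\d D^3$ be the map $e_\eps(v,s)\mapsto v$. We identify $D^3/\d D^3$ with $S^3$ so that $r$ and $\pr_\eps\circ\overline\phi$ agree on $H_3$. This condition does not depend on $\eps$.

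\begin{lemma}
\label{L:Parity}
For one value of $\eps$, the maps $r$ and $\pr_\eps\circ\overline\phi$ are based homotopic.
\end{lemma}
\begin{proof}
Using $e_0$, a based map $\Delta/\d\Delta\to S^3$ is a free loop in $\Omega^3S^3$. The degree-one component of $\Omega^3S^3$ has fundamental group $\pi_4(S^3)\cong\Z/2$, so it contains two homotopy classes of free loops. The map $\pr_0$ is a constant loop. The map $\pr_1$ is the loop $s\mapsto\rho_s^{-1}$, which is nontrivial because the $J$-homomorphism is an isomorphism. So the composite of $r$ with a homotopy inverse of $\overline\phi$ is homotopic to one of the two.
\end{proof}

We fix this value of $\eps$ for the rest of the paper. We use $e_\eps$ to identify $\Delta$ with $D^3\x S^1$ and $\d X$ with $S^2\x S^1$.

\begin{proposition}
\label{P:Block}
Let $g:M\to T$ be a map with $g(\mu)\subset T^{(1)}$. Then the map $M/\mu\to Y$ induced by $c\circ g$ is based homotopic to $u\circ r$ for some $u:S^3\to Y$.
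\end{proposition}
\begin{proof}
Consider $g_*:G\x\Z\to\Gamma$, and let $z$ be the image of a generator of $\Z$.

Suppose $z\neq 1$. Then $g_*(G)$ centralizes $z$, so it is cyclic by Lemma \ref{L:Centralizers}. It is also perfect, hence trivial. Since $T$ is aspherical, $g$ factors up to homotopy through $S^1$, and $c\circ g$ is nullhomotopic. Take $u$ to be constant.

Suppose $z=1$. Then $g$ factors up to homotopy through the projection $M\to H$. The complement of an open 3-simplex in $H$ has the homotopy type of a 2-complex, and $Y$ is 2-connected. So every map $H\to Y$ is homotopic to $u\circ c_H$ for some $u$.

In both cases the two maps $M/\mu\to Y$ in the statement are homotopic on $M$. Lemma \ref{L:Circle} completes the proof.
\end{proof}

\section{Splicing along framed links}
\label{S:Splicing}
We now construct a knot $K$ from a knot $L\subset S_L=S^{n+2}$ and a nonzero class $\alpha\in\pi_{n+1}(Y)$. We compute its group in Proposition \ref{P:Group}, and we establish its geometric properties in Proposition \ref{P:Standard}.

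\subsection{The construction}
Enlarge the tubular neighborhood of $L$ to radius 2. Polar coordinates then give a collar $S^n\x[1,2]\x S^1$ of the boundary of $C_L$. Let $x_0\in S^n$ be fixed by all the rotations $\rho_s$, and let $D^{n+1}\subset S^n\x(1,2)$ be a small ball centered at $(x_0,3/2)$. Thus
\[
D^{n+1}\x S^1\subset \Int C_L
\]
is a tubular neighborhood of a meridian of $L$.

Represent $\alpha$ by a map $D^{n+1}/\d D^{n+1}\to Y$, and take transverse preimages of one point in each summand. These are disjoint closed framed submanifolds $N_a,N_b\subset\Int D^{n+1}$ of codimension three. Let $N$ be their union, with components $N_1,\dots,N_\ell$ and tubular neighborhood $N\x D^3$. Let
\[
\widetilde\alpha:D^{n+1}/\d D^{n+1}\to\bigvee_{j=1}^\ell S^3
\]
be the Pontryagin--Thom map, which projects $N_j\x D^3$ to the $j$-th copy of $D^3/\d D^3$ and is constant elsewhere. Then
\begin{equation}
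\label{E:Fold}
\alpha=u_0\circ\widetilde\alpha,
\end{equation}
where $u_0$ is $a$ or $b$ on the $j$-th sphere according as $N_j$ lies in $N_a$ or $N_b$.

The exterior $C_L$ contains $N\x D^3\x S^1=N\x\Delta$. Put
\[
E:=C_L-N\x\Int\Delta, \qquad C:=E\cup_{N\x S^2\x S^1}(N\x X).
\]

\begin{definition}
The \emph{splice} $K=K(L,\alpha,H)$ is the sphere $S^n\x 0$ in $S_K:=C\cup(S^n\x D^2)$, where $S^n\x D^2$ is attached as in $S_L$.
\end{definition}

Thus $S_K$ is obtained from $S_L$ by replacing $N\x\Delta$ with $N\x X$. The same replacement turns $S_{L^*}$ into $S_{K^*}=C\cup_\tau(S^n\x D^2)$.

\subsection{The group of a splice}
Let $M_L$ be the quotient of $C_L$ in which the collar $S^n\x[1,2]\x S^1$ is collapsed onto $S^1$ by projection. It is homeomorphic to the closed manifold $C_L\cup(D^{n+1}\x S^1)$ obtained by surgery on $L$, and $\pi_1(M_L)=\pi_1(C_L)$. Let
\[
B:=M_L\cup M_1\cup\dots\cup M_\ell,
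\]
where each $M_j$ is a copy of $M$, attached by identifying $\mu$ with $S^1\subset M_L$. Define
\[
p:C\to B
\]
to be the quotient map to $M_L$ on $E$, and to be $(x,y)\mapsto\kappa(y)\in M_j$ on $N_j\x X$. On $N_j\x S^2\x S^1$, both formulas give the projection to $S^1$. Note that $p(\d C)=S^1$.

\begin{proposition}
\label{P:Group}
The map $p$ is an isomorphism on $\pi_1$, and $\pi_1(C)$ is normally generated by the image of $\pi_1(\d C)$.
\end{proposition}
\begin{proof}
Since $N\x S^1$ has codimension three, $\pi_1(E)=\pi_1(C_L)$. We attach $N_j\x X$ along a subspace with fundamental group $\pi_1(N_j)\x\Z$. In $\pi_1(C_L)$, the first factor dies because $N_j$ lies in a ball, and the second is generated by a meridian. By van Kampen's theorem, attaching $N_j\x X$ therefore amalgamates a copy of $\pi_1(X)$, with $\mu$ identified with the meridian. By Lemma \ref{L:X}(a), attaching $M_j$ to $M_L$ has the same effect. The meridian normally generates $\pi_1(C_L)$ and each copy of $\pi_1(X)$, so it normally generates $\pi_1(C)$.
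\end{proof}

\subsection{The ambient spheres}

\begin{proposition}
\label{P:Standard}
\
\begin{itemize}
\item[(a)] There are diffeomorphisms $S_K\cong S_L$ and $S_{K^*}\cong S_{L^*}$ under which $K$ is concordant to $L$ and $K^*$ is concordant to $L^*$.
\item[(b)] The Alexander modules of $K$ and $L$ are isomorphic.
\item[(c)] If $L$ is the unknot, then $K$ and $K^*$ are fibered. The fiber is acyclic, and its fundamental group is a free product of $\ell$ copies of $G$.
\item[(d)] In general $K=L\#K_0$, where $K_0$ is the splice formed from the unknot with the same $N$ and $H$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) Let $V:=W\x S^1$, with $W$ as in Lemma \ref{L:H}(c). Then $\d V=X\cup\Delta$, and $\Delta\incl V$ is a homotopy equivalence. Attach $N\x V$ to $S_L\x I$ along $N\x\Delta\x\{1\}$ and round the corners. The result is a cobordism $\Omega$ from $S_L$ to $S_K$ that deformation retracts onto $S_L$. By Lefschetz duality, $H_*(\Omega,S_K)=0$. By Proposition \ref{P:Group}, $S_K$ is simply connected. So $\Omega$ is a simply connected $h$-cobordism of dimension $n+3\geq 6$, and it is a product. The submanifold $L\x I$ is a concordance from $L$ to $K$. The same argument applies with $L^*$ and $K^*$ in place of $L$ and $K$.

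(b) The identity on $E$ and $\id\x\phi$ on $N\x X$ define a map $C\to C_L$. The infinite cyclic covers of $X$ and $\Delta$ are $H_0\x\R$ and $D^3\x\R$, and both are acyclic. By the K\"unneth theorem and the Mayer--Vietoris sequence, the induced map of infinite cyclic covers of $C$ and $C_L$ is a homology equivalence.

(c) The projections of $E$ and $N\x X$ to $S^1$ combine to a bundle projection $C\to S^1$. Its fiber is obtained from an $(n+1)$-ball by replacing $N\x D^3$ with $N\x H_0$. This fiber is acyclic by (b), and its fundamental group is computed as in Proposition \ref{P:Group}. Since $\tau$ commutes with the projection to $S^1$, both knots are fibered.

(d) The tube $D^{n+1}\x S^1$ lies in the product of a small $n$-disk around $x_0$ with the 2-disk of radius 2. This product meets $L$ in an unknotted ball pair, and nothing is changed outside it.
\end{proof}

\section{Distinguishing a splice from its twin}
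\label{S:Twins}
We keep the notation of Section \ref{S:Splicing}. We first identify one particular map from each of $S_K$ and $S_{K^*}$ to a wedge of 3-spheres. We then show that every map $\widehat f$ factors through it, and deduce the main theorems.

Define maps
\[
\psi:S_K\to\bigvee_{j=1}^\ell S^3, \qquad \psi^*:S_{K^*}\to\bigvee_{j=1}^\ell S^3
\]
by the same formula: a point $(x,y)\in N_j\x X$ goes to $r(y)$ in the $j$-th sphere, and all other points go to the basepoint.

\begin{lemma}
\label{L:Psi}
The map $\psi$ is nullhomotopic. The map $\psi^*$ is homotopic to the composite of a homotopy equivalence $S_{K^*}\to S^{n+2}$ with $\widetilde\alpha\circ\eta$.
\end{lemma}
\begin{proof}
Let $Q:S_K\to S_L$ and $Q^*:S_{K^*}\to S_{L^*}$ be given by $\id\x\phi$ on $N\x X$ and by the identity elsewhere. These are maps of degree $\pm1$ between homotopy spheres, so they are homotopy equivalences. Let
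\[
P:S_L\to D^{n+1}/\d D^{n+1}, \qquad P^*:S_{L^*}\to D^{n+1}/\d D^{n+1}
\]
be given by projection on the tube $D^{n+1}\x S^1$ and by the basepoint elsewhere.

The composite $\widetilde\alpha\circ P\circ Q$ sends $(x,y)\in N_j\x X$ to $\pr_\eps(\phi(y))$ in the $j$-th sphere, and it is constant elsewhere. The same holds for $\widetilde\alpha\circ P^*\circ Q^*$. So Lemma \ref{L:Parity} gives
\[
\psi\simeq\widetilde\alpha\circ P\circ Q,\qquad \psi^*\simeq\widetilde\alpha\circ P^*\circ Q^*.
\]

The maps $P$ and $P^*$ are the Pontryagin--Thom maps of the framed circle $\{(x_0,3/2)\}\x S^1$. In $S_L$, the union of $S^n\x D^2$ with the collar is the product of $S^n$ with a disk of radius 2. There our circle is a round circle in the disk over $x_0$, framed by its outward normal and a constant frame of $T_{x_0}S^n$. So $P$ is nullhomotopic.

In $S_{L^*}$, the union of $S^n\x D^2$ with the collar is identified with the same product by applying $\tau^{\pm1}$ at each radius of the collar. This fixes the circle and twists the frame of $T_{x_0}S^n$ by $\rho_s^{\pm1}$. So $P^*$ represents $\eta$.
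\end{proof}

We say that $H$ is \emph{large for $L$} if $c\circ g$ is nullhomotopic for every map $g:M_L\to T$. If $\pi_1(C_L)\cong\Z$, then every $H$ is large for $L$, because $g$ factors up to homotopy through a circle. For arbitrary $L$, every $H$ of sufficiently large volume is large for $L$, by Proposition \ref{P:Volume}.

\begin{theorem}
\label{T:Twins}
Let $K=K(L,\alpha,H)$.
\begin{itemize}
\item[(a)] If $H$ is large for $L$, then $K$ is inessential.
\item[(b)] If $\alpha\circ\eta\neq 0$, then $K^*$ is essential.
\end{itemize}
If both hypotheses hold, then $K$ is not reflexive.
\end{theorem}
\begin{proof}
(a) Let $f:S_K-K\to T$ be admissible. The complement $S_K-K$ deformation retracts onto $C$. Since $T$ is aspherical and $p$ is an isomorphism on $\pi_1$, the map $f$ is homotopic to $g\circ p$ for some $g:B\to T$. We may assume that $g(S^1)\subset T^{(1)}$, and then $g\circ p$ is admissible. By Proposition \ref{P:Homotopy}, we may therefore assume that $f=g\circ p$.

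Now $\widehat f$ is the composite
\[
S_K\to C/\d C\xrightarrow{\ p\ }B/S^1=(M_L/S^1)\vee\bigvee_{j=1}^\ell(M_j/\mu)\xrightarrow{\ \overline g\ }Y,
\]
where $\overline g$ is induced by $c\circ g$. On $M_L/S^1$, the map $\overline g$ is based nullhomotopic, by the hypothesis and Lemma \ref{L:Circle}. On $M_j/\mu$, it is based homotopic to $u_j\circ r$ for some $u_j:S^3\to Y$, by Proposition \ref{P:Block}. Hence
\[
\widehat f\simeq(u_1,\dots,u_\ell)\circ\psi,
\]
which is nullhomotopic by Lemma \ref{L:Psi}.

(b) We define a particular map $g:B\to T$. The circle $S^1\subset M_L$ generates $H_1(M_L)\cong\Z$, so there is a retraction $M_L\to S^1$. On $M_L$, let $g$ be this retraction followed by $\gamma:S^1\to T$. On $M_j=H\x S^1$, let $g$ be the projection onto $H_a$ or $H_b$, according as $N_j$ lies in $N_a$ or $N_b$. Each of these maps restricts to $\gamma$ on the common circle. So $g$ is well defined, and $f:=g\circ p$ is admissible for $K^*$.

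By construction $\widehat f=u_0\circ\psi^*$. By Lemma \ref{L:Psi} and \eqref{E:Fold}, this map is homotopic to a homotopy equivalence followed by $\alpha\circ\eta$. So it is not nullhomotopic.

The last statement holds because a homeomorphism $(S_K,K)\to(S_{K^*},K^*)$ would carry admissible maps to admissible maps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}]
Let $L$ be the unknot, let $\alpha$ be as in Lemma \ref{L:Alpha}, and let $H$ be any manifold as in Lemma \ref{L:H}. Put $K=K(L,\alpha,H)$. The twin $L^*$ is the unknot in the standard sphere. So by Proposition \ref{P:Standard}, both $K$ and $K^*$ are smooth knots in the standard sphere, and they satisfy (iii). Both have exterior $C$, which gives (i). Theorem \ref{T:Twins} gives (ii).

The commutator subgroup of the group of $K$ is the fundamental group of the fiber, a free product of $\ell\geq1$ copies of $G$. The group $G$ is freely indecomposable and not cyclic, so by the Kurosh subgroup theorem it is determined by the knot group. By Mostow rigidity, $G$ determines $\vol(H)$, and this volume takes infinitely many values.
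\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Sums}]
Take $\alpha$ as in Lemma \ref{L:Alpha}. By Lemma \ref{L:H} and Proposition \ref{P:Volume}, we can choose $H$ large for $L$. Then $K(L,\alpha,H)$ is not reflexive, by Theorem \ref{T:Twins}. The remaining claims follow from Proposition \ref{P:Standard}.
\end{proof}

\section{Examples}
\label{S:Examples}
We describe the framed link $N$ in the two lowest dimensions and then list the classes used in general. Here $L$ is the unknot.

\begin{example}[$n=3$]
We have $\alpha=b\circ\eta$, and $N$ is a single circle in $D^4$ with the twisted framing. This class is a suspension, and $K$ is a frame-spun knot of the type considered in \cite{Suciu}. The untwisted framing represents $0$, and Theorem \ref{T:Twins}(b) does not apply to it. This agrees with the fact that ordinary spun knots are reflexive.
\end{example}

\begin{example}[$n=4$]
We have $\alpha=[a,b]$, and $N$ is the Hopf link $(S^2\x 0)\sqcup(0\x S^2)$ in $S^5=\d(D^3\x D^3)$. After its boundary is capped off with a ball, the fiber of $K$ is the homology 5-sphere
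\[
(S^2\x H_0)\cup(H_0\x S^2)=\d(H_0\x H_0).
\]
The monodromy acts on each copy of $H_0$ in the left-hand expression by the Dehn twist of Section \ref{S:Rotations}. The knot group is $(G\x\Z)*_{\langle\mu\rangle}(G\x\Z)$.
\end{example}

Table \ref{Tab:Classes} lists the class $\alpha$ in each dimension, together with the summand of $\pi_{n+2}(Y)$ in which the twin is detected.

\begin{table}[h!]
\caption{Classes that give non-reflexive $n$-knots}
\label{Tab:Classes}
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
\hline
$n$ & $\alpha\in\pi_{n+1}(S^3\vee S^3)$ & $\alpha\circ\eta$ generates a copy of \\
\hline\hline
$3$ & $b\circ\eta$ & $\pi_5(S^3)\cong\Z/2$ \\
\hline
$4$ & $[a,b]$ & $\pi_6(S^5)\cong\Z/2$ \\
\hline
$5$ & $[a,b]\circ\eta$ & $\pi_7(S^5)\cong\Z/2$ \\
\hline
$6$ & $[a,[a,b]]$ & $\pi_8(S^7)\cong\Z/2$ \\
\hline\hline
$2j$ & $w_j$ & $\pi_{2j+2}(S^{2j+1})\cong\Z/2$ \\
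\hline
$2j+1$ & $w_j\circ\eta$ & $\pi_{2j+3}(S^{2j+1})\cong\Z/2$ \\
\hline
\end{tabular}
\end{table}

\end{document}
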